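\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Zint}{\mathbb{Z}}
\newcommand{\Rat}{\mathbb{Q}}
\newcommand{\Rea}{\mathbb{R}}
\newcommand{\Cplx}{\mathbb{C}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bd}{\boldsymbol{\delta}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\numberwithin{equation}{section}
\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{thm}[prop]{\bf Theorem}
\newtheorem{cor}[prop]{\bf Corollary}

\begin{document}

\title[Fuchsian systems with integral representations]
{Classification of Fuchsian systems with integral representations for all accessory parameters}
\author{Claude}
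\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all local monodromy data, of any rank and with any number of singularities, for which the general Fuchsian system is solved by integrals of Euler type. Apart from the rigid ones, they come by middle convolution from elliptic curves with an automorphism of order $2$, $3$, $4$ or $6$. In particular, outside the finite-gap case and the case found by Takemura, Heun's equation has such a solution for at most countably many values of the accessory parameter.
\end{abstract}

\maketitle

\section{Introduction}

An integral representation gives direct access to the global behaviour of the solutions of a linear differential equation. The model is Euler's integral for the hypergeometric function. Katz \cite{Katz} proved that every irreducible rigid Fuchsian system, i.e., one without accessory parameters, is built from a system of rank one by additions and middle convolutions. Its solutions are therefore again integrals of Euler type (see also \cite{Har}).

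The simplest equation with an accessory parameter is Heun's equation
\begin{equation}
\frac{d^2y}{dz^2}+\left(\frac{\gamma}{z}+\frac{\delta}{z-1}+\frac{\epsilon}{z-t}\right)\frac{dy}{dz}+\frac{\alpha\beta z-q}{z(z-1)(z-t)}y=0,
\label{Heun}
\end{equation}
where $\gamma+\delta+\epsilon=\alpha+\beta+1$. It is known to be solvable for every $q$ in the two cases
\begin{align}
&\gamma,\ \delta,\ \epsilon,\ \alpha-\beta\in\Zint+1/2, \label{case1}\\
&\gamma,\ \delta,\ \epsilon\in\Zint,\quad \alpha,\ \beta\in\Zint+1/2. \label{case2}
\end{align}
The first is the finite-gap case, where the Hermite-Krichever Ansatz applies (\cite{Tak4}). The second was found by Takemura \cite{Tak}. He considered the $2\times2$ system
\begin{equation}
\frac{dY}{dz}=\left(\frac{A_0}{z}+\frac{A_1}{z-1}+\frac{A_t}{z-t}\right)Y,
\label{system}
\end{equation}
where $A_i$ has eigenvalues $0,\theta_i$ and the eigenvalues of $A_0+A_1+A_t$ differ by $\theta_\infty$. Let $O_1$ be the set of quadruples with entries in $\Zint+1/2$, and $O_2$ the set of integer quadruples with even sum. Using the middle convolution, he expressed solutions for $(\theta_0,\theta_1,\theta_t,1-\theta_\infty)\in O_2$ as integrals of the Hermite-Krichever solutions for $O_1$.

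This transformation was developed in \cite{TakM,TakI}. Lam and Litt \cite{LL} used the same convolution to find all local systems of geometric origin with the local monodromy of the case $O_2$. Cantat and Loray \cite{CL} singled out $O_1\cup O_2$ by properties of the sixth Painlev\'e equation. In higher rank, Hiroe and Negami \cite[\S6.5]{HN} construct special non-rigid examples, and remark that integral representations are not to be expected in general. To our knowledge it has not been decided, even for Eq.(\ref{Heun}), which exponents allow an integral representation for all accessory parameters.

In this paper we answer this question for every rank, every number and position of the singularities, and arbitrary local monodromy. The integrals may have any number of variables, and the integrand may be any function with algebraic logarithmic derivative. We prove the following alternative (Theorem \ref{thm:main}). Suppose that additions and middle convolutions lead either to rank one, or to local monodromies $g_i$ with $g_i^{\ell_i}$ scalar, where $(\ell_1,\dots,\ell_k)$ is one of
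\begin{equation}
(2,2,2,2),\quad(3,3,3),\quad(4,4,2),\quad(6,3,2).
\label{sign}
\end{equation}
Then all solutions of all irreducible systems with the given local monodromy are Euler integrals. In every other case, the systems having such a solution lie in countably many subvarieties of codimension at least two in the moduli space. In particular, a general system with more than two accessory parameters never has such a solution. For Eq.(\ref{system}) the list $O_1\cup O_2$ is complete, and for Heun's equation so is the list in Eqs.(\ref{case1}, \ref{case2}). We also obtain analogues of the case $O_2$ in ranks $3$, $4$ and $6$. We do not determine the exceptional subvarieties themselves.

The existence part is an easy extension of the idea of \cite{Tak}, and the work lies in the converse. We first show, by the method of Simpson \cite{Sim93} and Budur-Wang \cite{BW}, that a moduli space filled by Euler integrals is essentially a finite quotient of an algebraic torus. We then degenerate to Higgs bundles to find out when this happens. Besides classical results, we use the local structure theorem of \cite{KS}, two cases of the solution of the Deligne-Simpson problem (\cite{CBH,Shu1}), and the irreducibility theorem of \cite{Shu2}. The last three references are recent preprints.

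The sections are arranged in the following way. In section \ref{sec:Euler}, we define Euler integrals. In section \ref{sec:MC}, we review the middle convolution and prove the existence part. In section \ref{sec:fam}, we obtain the torus. In section \ref{sec:Higgs}, we derive from it an obstruction on Higgs bundles, which is examined in sections \ref{sec:spec} and \ref{sec:ell}. In section \ref{sec:main}, we prove the classification, and in section \ref{sec:Heun} we apply it to Heun's equation.

\section{Fuchsian system and Euler integral}\label{sec:Euler}

Fix $D=\{t_1,\dots,t_k\}\subset\Proj^1$ and set $U=\Proj^1\setminus D$. A {\it datum} of rank $n$ is a tuple $\cC=(C_1,\dots,C_k)$ of conjugacy classes in $GL_n(\Cplx)$. Let $M=M(\cC)$ be the moduli space of irreducible local systems on $U$ with local monodromies $g_i\in C_i$. Unless the contrary is stated, we assume $M\neq\emptyset$. Then $M$ is smooth of dimension
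\begin{equation}
2d=2+(k-2)n^2-\sum_i\dim Z(g_i),
\label{dim}
\end{equation}
where $Z(g_i)$ is the centralizer. This is the number of accessory parameters of the system. The space $M$ is open in the affine variety $\overline M$ of semisimple local systems with local monodromies in the closures of the $C_i$.

\begin{prop}$($\cite[Theorem A]{Shu2}$)$ \label{prop:irr}
The variety $\overline M$, and hence $M$, is irreducible.
\end{prop}

Let $f:X\to U'$ be a dominant morphism from a smooth connected variety to a Zariski open subset $U'\subset U$. After shrinking $U'$, which we do freely, $f$ is smooth and is a topological fibration (\cite{Ver}). For a rank one local system $L$ on $X$, the twisted homology groups $H_p(X_z,L)$ of the fibres form a local system on $U'$. We say that $V\in M$ is {\it of Euler type} if $V|_{U'}$ is a composition factor of such a local system for some $f$, $L$ and $p\geq0$.

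An {\it Euler integral} is a function of the form
\begin{equation}
\int_{\sigma(z)}\Psi\,\omega .
\label{Euler}
\end{equation}
Here $X$ is affine, $\Psi$ is a multivalued function such that $d\log\Psi$ is a regular algebraic form on $X$, and $\omega$ is a regular relative $p$-form such that $\Psi\omega$ is closed on the fibres. The twisted cycle $\sigma(z)\in H_p(X_z,\Cplx\Psi)$ is locally constant in $z$. Integrals of the Hermite-Krichever Ansatz against $(z-w)^\kappa$ over Pochhammer contours, as in \cite{Tak}, are examples.

\begin{prop}\label{prop:equiv}
Let $V$ be the local system of solutions of an irreducible system with regular singularities. If one non-zero component of one solution is an Euler integral, then $V$ is of Euler type. If $V$ is of Euler type, then all components of all solutions are Euler integrals.
\end{prop}
\begin{proof}
The analytic continuations of a non-zero component span a local system isomorphic to $V$. If the component is given by Eq.(\ref{Euler}), this is a quotient of the local system generated by $\sigma$.

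Conversely, let $V$ be of Euler type. By the Mayer-Vietoris spectral sequence we may assume that $X$ is affine and that the regular singular connection attached to $L$ lives on the trivial bundle. Thus $L=\Cplx\Psi$. By \cite{Del}, the twisted de Rham cohomology $\mathcal N$ of the fibres is a regular singular connection, dual to $H_p(X_z,L)$ under integration. Hence the differential module of the system is a subquotient $\mathcal N'/\mathcal N''$ of $\mathcal N$. Lift its basis to forms $\omega_1,\dots,\omega_n$. A solution is a flat functional on $\mathcal N'/\mathcal N''$. Locally it extends to a flat functional on $\mathcal N$, which is a cycle $\sigma$. The components of the solution are then $\int_\sigma\Psi\omega_j$.
\end{proof}

\section{Middle convolution and Hermite-Krichever Ansatz}\label{sec:MC}

We recall Katz's operations (\cite{Katz,DR,CBS,Yam}). An {\it addition} is the tensor product with a rank one local system on $U$. Next let $\xi_1,\dots,\xi_k\in\Cplx^*$ have product different from $1$, and take a coordinate with $\infty\notin D$. Twist $V$ so that $g_i$ becomes $g_i/\xi_i$, apply the middle convolution whose parameter keeps the monodromy at $\infty$ scalar, and remove this scalar by another twist. The result has rank
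\begin{equation}
n'=\sum_i\rank(g_i-\xi_i)-n,
\label{newrank}
\end{equation}
which is positive if $n\geq2$. When $n'>0$, the operation gives an isomorphism of varieties $M(\cC)\simeq M(\cC')$, whose inverse is of the same kind. Two data are {\it equivalent} if they are connected by these operations and by inserting or deleting points with trivial monodromy.

\begin{prop}\label{prop:MC}
These operations preserve the property of being of Euler type.
\end{prop}
\begin{proof}
A twist can be absorbed in $L$. Assume $\infty\notin U'$. The middle convolution of $V$ is a subquotient of $H_1(U'\setminus\{z\},V\otimes(z-w)^\kappa)$ with $\kappa\notin\Zint$. For any local system on $U'$ in place of $V$, the corresponding $H_0$ and $H_2$ vanish. So this functor is exact, and by the Leray spectral sequence it sends $H_p(X_w,L)$ to $H_{p+1}(X\setminus X_z,L\otimes(z-f)^\kappa)$.
\end{proof}

Choose matrices $R_i$ with $\exp(-2\pi\sqrt{-1}R_i)\in C_i$, such that no two eigenvalues of $R_i$ differ by a non-zero integer. Set $N=-\sum_i\tr R_i\in\Zint$. Let $\zeta_{i1},\dots,\zeta_{iw_i}$ be the roots of the minimal polynomial of $R_i$, with multiplicity, and define $\mu_{ij}$ by
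\begin{equation}
\rank\prod_{l\leq j}(R_i-\zeta_{il})=n-\mu_{i1}-\dots-\mu_{ij}.
\label{mu}
\end{equation}
We order the roots so that $\mu_{i1}\geq\mu_{i2}\geq\cdots$. Let $\nu_i=(\nu_{i1}\geq\dots\geq\nu_{ir_i})$ be the dual partition. Then $r_i=\mu_{i1}$ is the largest dimension of an eigenspace of $g_i$, and
\begin{equation}
\dim Z(g_i)=\sum_j\mu_{ij}^2=\sum_{l,l'}\min(\nu_{il},\nu_{il'})=\sum_l(2l-1)\nu_{il}.
\label{cent}
\end{equation}

We call $\cC$ {\it reduced} if $n\geq2$, no $C_i$ is scalar, and $\sum_i(n-r_i)\geq2n$. This forces $k\geq3$. Every datum is equivalent to one which has rank one or is reduced. Indeed, take an equivalent datum of minimal rank, and suppose $n\geq2$. Remove the scalar classes by an addition, and let $\xi_i$ have an eigenspace of dimension $r_i$. The required inequality follows from Eq.(\ref{newrank}) if $\prod\xi_i\neq1$, and it is Scott's inequality \cite{Sco} if $\prod\xi_i=1$.

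Two kinds of reduced data need separate treatment. Take $(\ell_1,\dots,\ell_k)$ from Eq.(\ref{sign}), and set $\ell=\ell_1$ and $n=m\ell$. Up to renumbering the points, we say that $\cC$ is {\it affine} if $\nu_i=(\ell_i,\dots,\ell_i)$ for all $i$. We say that it is {\it extended} if this holds for $i\geq2$, while $m\geq2$ and
\begin{equation}
\nu_1=(\ell+1,\ell^{\,m-2},\ell-1),\quad\mbox{i.e.,}\quad(\mu_{1j})_j=(m^{\ell-1},m-1,1),
\label{ext}
\end{equation}
where exponents denote repetition. In both cases we set
\[
\tau=-\sum_{i=1}^k\frac{\ell}{\ell_i}\sum_{j=1}^{\ell_i}\zeta_{ij}.
\]
We need the following part of the solution of the Deligne-Simpson problem, where $M\neq\emptyset$ is of course not assumed.

\begin{prop}$($\cite[Theorem 1.1]{CBH}, \cite{CBS,Shu1}$)$ \label{prop:DS}
For an affine datum, $M\neq\emptyset$ if and only if $e^{2\pi\sqrt{-1}\tau}$ is a primitive $m$-th root of unity. For an extended datum, $M\neq\emptyset$ implies $\tau\notin\Zint$.
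\end{prop}

Let $\varpi:E=\Cplx/\Omega\to\Proj^1$ be the cyclic covering of degree $\ell$ with ramification indices $\ell_i$ over $t_i$. We denote by $x$ the coordinate on $\Cplx$ and arrange $\varpi(0)=t_1$. Up to a M\"obius transformation, $\varpi$ is $\wp$, $\wp'$, $\wp^2$ or $\wp^3$.

\begin{prop}\label{prop:HK}
If $(\ell_i)$ is as in Eq.(\ref{sign}) and each $g_i^{\ell_i}$ is scalar, then every $V\in M$ is of Euler type.
\end{prop}
\begin{proof}
The projective monodromy factors through the orbifold fundamental group $\Omega\rtimes\Zint/\ell\Zint$. Lifts of two generators of $\Omega$ commute up to a scalar, which is an $n$-th root of unity because it has determinant one. Hence $V$ has abelian monodromy on the preimage $X$ of $U$ in $\Cplx/n\Omega$. So $V$ is a composition factor of the direct image of a rank one local system on $X$. This is the case $p=0$ of the definition.
\end{proof}

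The rank one local systems in this proof are spanned by functions $e^{\kappa x}\prod_a\sigma(x-a)^{\rho_a}$, with $\sigma$ the Weierstrass function of $n\Omega$. This extends the Hermite-Krichever Ansatz, and by Proposition \ref{prop:MC} each middle convolution adds one variable of integration. We call a datum {\it elliptic} if it is affine and each $g_i^{\ell_i}$ is scalar. Such representations also underlie the algebras of \cite{EOR}.

\section{Families of Euler integrals}\label{sec:fam}

Let $M_{dR}$ be the quasi-projective moduli space of irreducible logarithmic connections on $(\Proj^1,D)$ with residues conjugate to $R_i$ (\cite{Sim94}). The monodromy map $M_{dR}\to M$ is biholomorphic (\cite{Del}). We compare the two algebraic structures.

By a {\it pair} we mean a covering homomorphism of complex Lie groups $e:G\to T$, where $T$ is an algebraic torus and $G$ is an algebraic extension of an abelian variety $A$ by a vector group. An irreducible closed subvariety of $T$ (resp. $T\times M$) is {\it bialgebraic} if the irreducible components of its preimage in $G$ (resp. $G\times M_{dR}$) are algebraic. These components are permuted transitively by $\ker e$, so it suffices that one of them be algebraic. The next proposition is essentially contained in \cite{Sim93,BW}.

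\begin{prop}\label{prop:Ax}
A bialgebraic subvariety $Y\subset T$ is a translate of a subtorus $T_0=e(G_0)$, where $G_0\subset G$ is a connected algebraic subgroup. If $e$ is bijective, then $\dim Y$ is even.
\end{prop}
\begin{proof}
We use Ax's theorem \cite[Theorem 1]{Ax}: if an irreducible analytic germ $K$ at the identity of an algebraic group lies in an analytic subgroup $B$ and has Zariski closure $\overline K$, then $\overline K$ and $B$ lie in an analytic subgroup of dimension at most $\dim\overline K+\dim B-\dim K$.

After a translation, $0$ is a smooth point of a component $Y'$ of $e^{-1}(Y)$. Let $G_0$ and $T_0$ be the subgroups generated by $Y'$ and $Y$. They are algebraic, and $e(G_0)=T_0$. Let $K$ be the germ of the graph of $e|_{Y'}$, and $B$ the graph of $e|_{G_0}$. The algebraic group generated by $\overline K\subset Y'\times Y$ maps onto $G_0$ and onto $T_0$. These groups have no common non-trivial algebraic quotient, so it is $G_0\times T_0$. Ax's theorem gives $2\dim T_0\leq\dim Y+\dim T_0$, whence $Y=T_0$.

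If $e$ is bijective, then $\dim T_0=\rank\pi_1(G_0)$, which is twice the dimension of the abelian part of $G_0$.
\end{proof}

\begin{thm}\label{thm:torus}
Assume that the points of Euler type are not contained in a countable union of closed subvarieties of $M$ of codimension at least two. Then the following holds.
\begin{itemize}
\item[(T)] $M\simeq(T\setminus Z)/\Gamma$, where $T$ is an algebraic torus, $Z$ is closed of codimension at least two, and $\Gamma$ is a finite group of automorphisms of the variety $T$ which acts freely on $T\setminus Z$ and preserves a complex structure on $H_1(T,\Rea)$.
\end{itemize}
\end{thm}
\begin{proof}
{\it Step 1.} Fix $f:X\to U'$ and $p$. Let $T$ be the identity component of the group of rank one local systems on $X$. Every component is of the form $L_0\otimes T$ with $L_0$ of finite order. Set
\[
\cR=\{(L,V)\in T\times M\mid V\mbox{ is a composition factor of }H_p(X_z,L_0\otimes L)\}.
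\]
These homology groups are computed by specializing a finite complex of free $\overline\Rat[T]$-modules, and generators of $\pi_1(U')$ act through chain maps of this complex. By elimination of quantifiers, $\cR$ is constructible and defined over the countable field generated by $\overline\Rat$ and the eigenvalues of the $C_i$. As $f$, $p$ and $L_0$ vary, only countably many subsets of $M$ therefore occur as images of $\cR$.

Let $R$ be an irreducible component of the closure $\overline\cR$, and $M_R$ the closure of its image in $M$. Since $M$ is irreducible of even dimension, it is enough to show that $\dim M_R$ is even, and that (T) holds if $M_R=M$.

{\it Step 2.} We show that $R$ is bialgebraic. Take a smooth projective compactification $\overline X$ with normal crossing boundary. Let $G$ be the group of rank one logarithmic connections whose line bundle lies in $\mathrm{Pic}^0(\overline X)$. Its Lie algebra is $H^1(X,\Cplx)$, and monodromy defines a pair $e:G\to T$. We also write $e$ for $G\times M_{dR}\to T\times M$.

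Choose a countable algebraically closed field $k_0\subset\Cplx$ over which $X$, $\overline X$, $f$, $D$, the $\zeta_{ij}$ and the connection of $L_0$ are defined. By the comparison and regularity theorems of \cite{Del}, membership in $e^{-1}(\cR)$ means that an algebraic connection is a subquotient of the dual of an algebraic Gauss-Manin connection. Thus $e^{-1}(\cR)$ is invariant under $\mathrm{Aut}(\Cplx/k_0)$. The orbit of a point is dense, in the classical topology, in the smallest $k_0$-subvariety containing it. Hence $e^{-1}(\cR)$ is covered by countably many irreducible algebraic subvarieties contained in $e^{-1}(\overline\cR)$. By Baire's theorem each component of $e^{-1}(R)$ is one of them.

{\it Step 3.} From now on we use only that $R$ is bialgebraic and generically finite over its image in $T$. The closure of this image is bialgebraic, as one sees by projecting a component of $e^{-1}(R)$ to $G$. By Proposition \ref{prop:Ax} we may translate and pass to a smaller pair, so that $R$ dominates $T$.

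The components of the fibres of $R\to M$ are also bialgebraic. So each point of $R$ lies on an orbit, contained in $R$, of a bialgebraic subtorus $T_0$ of dimension at least $\dim R-\dim M_R$. There are countably many subtori, and for each of them the set of such points is closed. Hence $R$ is invariant under one such $T_0$. Dividing by $T_0$ and $G_0$, we may assume that $R$ is dominant and generically finite over both $T$ and $M_R$.

Every component of $e^{-1}(R)$ now dominates $G$, so their number is at most the degree of $R\to T$. Thus $e^{-1}(R)$ is algebraic. Its fibre over a general point of $M_R$ is discrete, hence finite, and is stable under $\ker e$. So $\ker e$ is finite, and after dividing by it we may assume that $e$ is bijective. By Proposition \ref{prop:Ax}, $\dim M_R=\dim T$ is even and $T$ contains no bialgebraic divisor.

{\it Step 4.} Suppose $M_R=M$, and identify $G$ with $T$ as a manifold. Let $Z_0\subset T$ be the set of points near which $R\to T$ is not a finite unramified covering. It is a proper closed subvariety for both algebraic structures, so it has codimension at least two. Hence $\pi_1(T\setminus Z_0)=\pi_1(T)=\pi_1(A)$, and the covering is the restriction of an isogeny for both structures. Passing to this isogeny, we obtain a dominant map $\phi:T\setminus Z_0\to M$ which is algebraic for both structures. Its ramification divisor is empty, because its components would have bialgebraic closures.

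As $\overline M$ is affine, $\phi$ extends to $T\to\overline M$. Let $T\setminus Z$ be the preimage of $M$. Then $Z\subset Z_0$, and $\phi$ is \'etale on $T\setminus Z$. We claim that it is finite over $M$. Let $P$ be the normalization of $M$ in the function field of $T$. It contains $T\setminus Z$ as an open subset. As an analytic space it is also the normalization of $M_{dR}$ in the function field of $G$, since both are normal finite covers which agree outside a proper analytic subset of $M$.

Given a point of $P$, take a holomorphic disc centred there whose punctured disc lies in $T\setminus Z_0$. The map from the punctured disc to $A$ is meromorphic at the centre, so it extends. The boundary loop is therefore trivial in $\pi_1(A)=\pi_1(T)$. The coordinates of $T$ are also meromorphic on the disc, and it follows that they have neither a zero nor a pole at the centre. So the disc maps to $T$. Its centre lies over $M$, hence in $T\setminus Z$. This proves $P=T\setminus Z$.

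The Galois closure of this covering comes from a further isogeny, so we may assume that $\phi$ is Galois, with group $\Gamma$. The elements of $\Gamma$ extend to automorphisms of the affine variety $T$. They are also birational maps of $G$, so they act holomorphically on its Albanese variety $A$. This gives the complex structure.
\end{proof}

\section{Degeneration to Higgs bundles}\label{sec:Higgs}

Let $\cH\to\Cplx$ be the moduli space of slope stable logarithmic $\hbar$-connections $(\cE,\nabla)$ on $(\Proj^1,D)$, $\hbar\in\Cplx$, of rank $n$ and degree $N$, such that
\begin{equation}
\rank\prod_{l\leq j}(\Res_{t_i}\nabla-\hbar\zeta_{il})=n-\mu_{i1}-\dots-\mu_{ij}
\label{res}
\end{equation}
for all $i,j$. It is quasi-projective (\cite{Sim94}). For $\hbar\neq0$, the irreducible locus of the fibre $\cH_\hbar$ is identified with $M$ through $\nabla/\hbar$. The fibre $\cH_0$ consists of stable Higgs bundles $(\cE,\Phi)$ whose residue at $t_i$ is nilpotent of Jordan type $\nu_i$. We write $\Phi=u\,dz/z$ in a local coordinate $z$ at $t_i$.

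The map $\cH\to\Cplx$ is smooth by the usual argument (cf. \cite{IIS}). Namely, the images of the products in Eq.(\ref{res}) define flags, and they identify $\cH$ with an open part of the moduli of parabolic $\hbar$-connections. The obstruction space is Serre dual to the space of endomorphisms, which is $\Cplx$, so obstructions are detected on the determinant. They vanish there because $N=-\sum\tr R_i$.

We call a point of $\cH_0$ {\it admissible} if it is not in the closure of the set of reducible connections with $\hbar\neq0$. Admissible points form a Zariski open subset $\cH_0^\circ$.

\begin{prop}\label{prop:limit}
Let $(\cE,\Phi)\in\cH_0$ be non-admissible. Then there are non-zero Higgs bundles $F$ and $Q$, a generically exact sequence $0\to F\to\cE\to Q\to0$ of Higgs bundles, and decompositions $\mu_{ij}=\mu^F_{ij}+\mu^Q_{ij}$ with the following properties. For $P=F,Q$ we have $\deg P=-\sum\mu_{ij}^P\zeta_{ij}$, and at each $t_i$ there is a chain
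\[
P=P^0\supset\dots\supset P^{w_i}=zP,\qquad\dim P^{j-1}/P^j=\mu^P_{ij},\qquad uP^{j-1}\subset P^j.
\]
\end{prop}
\begin{proof}
There is a family $\tilde\cE$ over a discrete valuation ring, with special fibre $(\cE,\Phi)$, whose generic fibre has $\hbar\neq0$ and a proper non-zero invariant subbundle. Let $\tilde\cE^j$ be the sheaf of sections whose value at $t_i$ lies in the image of the $j$-th product in Eq.(\ref{res}). The operator $\nabla_{z\partial_z}-\hbar\zeta_{ij}$ maps $\tilde\cE^{j-1}$ to $\tilde\cE^j$. Intersect the $\tilde\cE^j$ with the invariant subbundle, and take the double duals of their images in the quotient. This gives two chains of reflexive, hence locally free, sheaves on a regular surface. The inclusions are isomorphisms away from $t_i$, so their colengths are the same on both fibres. On the generic fibre the degrees are given by the residue theorem. Restriction to the special fibre gives the assertion.
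\end{proof}

\begin{prop}\label{prop:obs}
Assume (T). Let $J\to\cH_0^\circ$ be a finite morphism from an abelian variety.\\
(i) The map $\pi_1(J)\to\pi_1(\cH_0^\circ)$ is injective.\\
(ii) Suppose that $J$ is a fibre of a topological fibre bundle, and that the map to $\cH_0^\circ$ extends continuously to the total space. Then $H_1(J,\Rat)$ embeds in $H_1(T,\Rat)$ so that each monodromy transformation of the bundle is the restriction of an element of $\Gamma$.
\end{prop}
\begin{proof}
The variety $\cH_0^\circ$ has a compact deformation retract. Since $\cH\to\Cplx$ is a submersion, we can push this compact set into the irreducible locus of a nearby fibre. We obtain a continuous map $\iota:\cH_0^\circ\to M$, homotopic in $\cH$ to the inclusion. Let $c_1$ be the class of an ample line bundle on $\cH$, restricted to $M$. Its pull-back to $J$ is a polarization.

The map $J\to M$ lifts to $J'\to T\setminus Z$ for a finite covering $J'$ of $J$. Since $Z$ has real codimension at least four, $H^2(T\setminus Z,\Rat)=\bigwedge^2H^1(T,\Rat)$. So the non-degenerate form on $H_1(J',\Rat)=H_1(J,\Rat)$ given by $c_1$ is pulled back from $H_1(T,\Rat)$. Hence $H_1(J,\Rat)\to H_1(T,\Rat)$ is injective, and so is $\pi_1(J)\to\pi_1(M)$. This proves (i). In (ii), the monodromy is induced by conjugation in the fundamental group of the total space, and thus by conjugation in $\pi_1(M)$. The latter acts on $\pi_1(T)$ through $\Gamma$.
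\end{proof}

\section{Spectral curves}\label{sec:spec}

In this section $\cC$ is reduced, and neither affine nor extended. We show that (T) fails.

Let $\phi_i$ be the piecewise linear function on $[0,n]$ which interpolates the values $\phi_i(\nu_{i1}+\dots+\nu_{il})=l$ for $0\leq l\leq r_i$. It is convex. We call its break points in $(0,n)$ {\it corners}. For $1\leq j\leq n$ set
\begin{align*}
&h_{ij}=\lceil\phi_i(j)\rceil=\lfloor\phi_i(j-1)\rfloor+1,\qquad e_j=(k-2)j-\sum_ih_{ij},\\
&\cB_j=H^0\Big(\Proj^1,K(D)^{\otimes j}\big(-\sum_ih_{ij}t_i\big)\Big),\qquad\cB=\bigoplus_j\cB_j,
\end{align*}
where $K$ is the canonical bundle. This is the parabolic Hitchin base (see \cite{BK}). The line bundle defining $\cB_j$ has degree $e_j$. We have $e_1=-2$ and $e_n=(k-2)n-\sum r_i\geq0$.

\begin{prop}\label{prop:comb}
We have $e_j\geq-1$ for $2\leq j\leq n$, and $e_j\geq0$ if $j$ is a corner of some $\phi_i$. Moreover $\dim\cB=d\geq2$.
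\end{prop}
\begin{proof}
Set $s=j-1$ and $\varepsilon_i=sr_i-n\lfloor\phi_i(s)\rfloor$. Then
\begin{equation}
n(e_j+2)=se_n+\sum_i\varepsilon_i.
\label{ej}
\end{equation}
By convexity $\varepsilon_i\geq0$. If $\varepsilon_i=0$, then all parts of $\nu_i$ are equal to one integer $\ell_i\geq2$, which divides $n$ and $s$. If $e_j\leq-2$, this holds for all $i$ and $e_n=0$. Then $\sum1/\ell_i=k-2$, whose solutions are those in Eq.(\ref{sign}), and $\cC$ would be affine. Hence $e_j\geq-1$.

Suppose that $e_j=-1$ at a corner $j$ of $\phi_1$, say. Set $l=\phi_1(j)$, $l'=r_1-l$ and $a=\nu_{1l}$. Write $j=la+A$ and $n-j=l'(a-1)-B$, so that $A,B\geq0$. As $\lfloor\phi_1(s)\rfloor=l-1$, Eq.(\ref{ej}) gives
\[
se_n+\sum_{i\geq2}\varepsilon_i=nl-sr_1=1-(l-1)(l'-1)-Al'-Bl.
\]
This number is $0$ or $1$. Since $k\geq3$, some $\varepsilon_i$ with $i\geq2$ vanishes. So $n$ and $s$ have a common factor, and the number is $0$. Thus $e_n=0$, $\varepsilon_i=0$ for all $i\geq2$, and there are three possibilities.

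If $l=l'=2$ and $A=B=0$, then $s$ is odd and $n=2s$. Then $e_n/2=(k-2)s-2-\sum_{i\geq2}s/\ell_i$ is odd, which is absurd. If $A=l'=1$ and $B=0$, then $\nu_1$ has the form in Eq.(\ref{ext}) with $\ell=a$ and $s=n-\ell$. If $B=l=1$ and $A=0$, it has this form with $\ell=a-1=s$. In the last two cases every $\ell_i$ divides $\ell$, and $e_n=0$ shows that $\cC$ is extended. This proves the assertion on corners.

Eqs.(\ref{dim}, \ref{cent}) give $\sum_{j=1}^n(e_j+1)=d-1$, so $\dim\cB=d$. As $\cC$ is not affine, either $e_n\geq1$ or there is a corner. Hence $d\geq2$.
\end{proof}

For $b=(a_j)\in\cB$, consider the curve
\begin{equation}
w^n+a_2w^{n-2}+\dots+a_n=0
\label{curve}
\end{equation}
in the total space of $K(D)$. Let $\Sigma_b$ be its normalization.

\begin{prop}\label{prop:curve}
For general $b$, the curve $\Sigma_b$ is connected of genus $d$. Its ramification indices over $t_i$ are the parts of $\nu_i$, and $w$, written in the frame $dz/z$, is a local coordinate at each point over $t_i$.
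\end{prop}
\begin{proof}
Over $U$, the linear system spanned by $w^n$ and the $\cB_jw^{n-j}$ has no base points, since $e_n\geq0$. The field generated by the functions $a_j/w^j$ contains a non-constant function on $\Proj^1$. Indeed, if $e_n\geq1$ we take a ratio of two elements of $\cB_n$. Otherwise we take $a_j^n/a_n^j$ for a corner $j$ of $\phi_i$, which has order $n\phi_i(j)-jr_i<0$ at $t_i$. So the image of the linear system is a surface. By Bertini's theorems the general curve is irreducible and smooth over $U$.

By Proposition \ref{prop:comb}, the Newton polygon of Eq.(\ref{curve}) at $t_i$ is the graph of $\phi_i$, and the coefficients at its vertices other than the origin vary freely. Each edge polynomial thus has distinct non-zero roots. So the roots $w$ have distinct leading terms of the form $cz^{1/\nu_{il}}$, which gives the local assertions. By Eq.(\ref{cent}) the discriminant has order $\dim Z(g_i)-r_i$ at $t_i$. Its degree is $(k-2)n(n-1)$, so the genus $g$ satisfies
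\[
2g-2=-2n+(k-2)n(n-1)-\sum_i(\dim Z(g_i)-r_i)+\sum_i(n-r_i)=2d-2.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:general}
Condition (T) fails for a reduced datum which is neither affine nor extended.
\end{prop}
\begin{proof}
Assume (T). By Proposition \ref{prop:curve}, the direct image of a line bundle of suitable degree on a general $\Sigma_b$, with Higgs field $w$, has degree $N$ and satisfies Eq.(\ref{res}). It has no invariant subsheaf of intermediate rank. So it is stable, and it is admissible by Proposition \ref{prop:limit}. It also determines the line bundle. Apply Proposition \ref{prop:obs} (ii) to the relative Picard variety over a dense open subset of $\cB$. We see that the monodromy on $H_1(\Sigma_b,\Rat)$ is finite. On a finite covering, the period map then takes values in a bounded domain, so it is constant. By Torelli's theorem, all general $\Sigma_b$ are isomorphic to one curve $\Sigma$ of genus $d\geq2$.

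Suppose first that $\cB=\cB_n$. Then $\Sigma_b$ is a cyclic covering of $\Proj^1$, branched over $D$ and over $e_n=d-1\geq1$ further points which move freely. This is impossible, because $\Sigma$ has finitely many automorphisms and $k\geq3$.

Hence there is a non-zero $a_j\in\cB_j$ with $j<n$. The corresponding curve is $w^{n-j}(w^j+a_j)=0$. Let $\Sigma'$ be the normalization of its reduced part $w^j+a_j=0$. Since $w$ vanishes over $D$, it is a non-zero holomorphic differential on each component of $\Sigma'$, so no component is rational. Join this point of $\cB$ to a general point by a line. After a finite base change, the total space of the family is birational over the base to a product with $\Sigma$, and it is smooth at the general points of $\Sigma'$. A birational map of smooth surfaces contracts only rational curves. Therefore each component of $\Sigma'$ has genus $d$.

On the other hand, decompose the holomorphic differentials on $\Sigma'$ under the cyclic group of order $j$. The eigenvectors have the form $a\,w^{1-s}$, where $1\leq s\leq j$ and $a$ is a rational section of $K(D)^{\otimes s}$. Square integrability shows that $a$ is regular on $U$ and that
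\[
\ord_{t_i}a>\frac{s-1}{j}\ord_{t_i}a_j\geq\frac{s-1}{j}\phi_i(j)\geq\phi_i(s-1).
\]
Thus $a\in\cB_s$. The sum of the genera of the components of $\Sigma'$ is at most $\sum_{s\leq j}\dim\cB_s<d$, which is a contradiction.
\end{proof}

\section{Higgs bundles from elliptic curves}\label{sec:ell}

Now let $\cC$ be affine or extended, and let $\varpi:E\to\Proj^1$ be as in section \ref{sec:MC}. Our constructions are modelled on the description of Higgs moduli spaces as Hilbert schemes in \cite{Gro}, although we use no result of that paper.

Let $W$ be a vector bundle of rank $m$ on $E$ with an automorphism $c$. Then $(\varpi_*W,c\,dx)$ is a logarithmic Higgs bundle of degree $\deg W-n$. Its residue at $t_i$ has all Jordan blocks of size $\ell_i$, and all eigenvalues of $u$ have order $1/\ell_i$. At $t_1$ we use the coordinate $z=x^\ell$, so that $u=cx/\ell$.

\begin{prop}\label{prop:sub}
Suppose that a non-admissible point of $\cH_0$ is generically isomorphic to $(\varpi_*W,c\,dx)$. Then one of the bundles $P=F,Q$ of Proposition \ref{prop:limit} satisfies
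\[
\rank P=s\ell\quad(0<s<m),\qquad\deg P=s\tau,\qquad u^\ell P=zP\ \mbox{ at }t_1.
\]
\end{prop}
\begin{proof}
In the affine case take $P=F$. In the extended case $\mu_{1,\ell+1}=1$, and we choose $P$ with $\mu^P_{1,\ell+1}=0$. The determinant of $u$ on $P$ has order $\rank P/\ell_i$ at $t_i$. So $\ell$ divides $\rank P$, and $uP^{j-1}\subset P^j$ gives $\mu^P_{ij}\leq\rank P/\ell_i$. The sum of the $\mu^P_{ij}$ over $j\leq\ell_i$ is $\rank P$. Hence equality holds and $P^j=uP^{j-1}$ for all $j\leq\ell_i$.
\end{proof}

\begin{prop}\label{prop:extended}
Condition (T) fails for an extended datum.
\end{prop}
\begin{proof}
We have $N=m\tau+\eta$ with $\eta=\zeta_{1\ell}-\zeta_{1,\ell+1}$, and $\tau\notin\Zint$ by Proposition \ref{prop:DS}. Call $\tau$ {\it resonant} if $s\tau\in\Zint$ for some $0<s<m$. We first choose the $R_i$ so that there are integers $a,b$ with
\begin{equation}
N=mb-a,\quad0<a<m,\quad\mbox{and }b-1<\tau<b\mbox{ if $\tau$ is resonant}.
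\label{ab}
\end{equation}
In the resonant case take all $\zeta_{ij}$ with real part in $[0,1)$, and set $b=\lceil\tau\rceil$. Then $\eta$ is real, $|\eta|<1$ and $1<m(b-\tau)<m-1$. So $a=m(b-\tau)-\eta$ is as required. In the other case we only need $m\nmid N$. This is clear if $\eta=0$. If $\eta\neq0$, the eigenvalue $\zeta_{1,\ell+1}$ of $R_1$ has multiplicity $1$ modulo $m$, and we shift it by $1$ if necessary.

Let $\mathcal P$ be the contractible space of monic polynomials of degree $m$ with roots in a small disc about $1$. For $p\in\mathcal P$ we consider bundles $W$ with an endomorphism $y$ of characteristic polynomial $p$, of two kinds:
\begin{itemize}
\item[(a)] $W=L\otimes\Cplx[y]/(p)$, where $L$ is a fixed line bundle of degree $b+\ell$;
\item[(b)] $W=L_1\oplus\dots\oplus L_m$ with $\deg L_i=b+\ell$, where $p$ has distinct roots and $y$ acts on $L_i$ by the $i$-th root.
\end{itemize}
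Let $c$ be the principal value of $y^{1/\ell}$, which is a polynomial in $y$. Take a cyclic vector $v$ for $y$ in the fibre $W_0$ at $0\in E$. It is unique up to automorphisms of $(W,y)$. Let $S$ be the span of $v,yv,\dots,y^{m-a-1}v$, and let $W'\subset W$ be the sheaf of sections with value in $S$ at $0$. We claim that $(\varpi_*W',c\,dx)$ belongs to $\cH_0^\circ$.

Its degree is $mb-a=N$. Near $0$ we have $xW\subset W'$. Hence $uW'\subset W'$, $u^jW'\supset zW'$ for $j<\ell$, and $u^{\ell+1}W'\subset zW'$. Also $u^\ell W'=zyW'$ and $\dim(S+yS)=\dim S+1$. The $j$-th power of the residue at $t_1$ therefore has rank $n-jm$ for $j<\ell$, rank $1$ for $j=\ell$, and rank $0$ for $j=\ell+1$. This is Eq.(\ref{res}).

The ratio of $dx$ to a rational differential on $\Proj^1$ generates the function field of $E$, and its $\ell$-th power is a function on $\Proj^1$. So an invariant subsheaf is generically stable under $y$, under $c$, and under the functions on $E$. If saturated, it is $\varpi_*(W_1\cap W')$, where $W_1=\ker p_1(y)$ for a divisor $p_1$ of $p$. Let $s=\deg p_1$ with $0<s<m$. The fibre of $W_1$ at $0$ meets $S$ in dimension $\max(0,s-a)$. So the subsheaf has degree $sb-\min(s,a)<sN/m$, which proves stability. We also see that $S$ contains no non-zero $y$-stable subspace.

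Suppose that the point is not admissible, and take $P$ from Proposition \ref{prop:sub}. Then $\tau$ is resonant and $P$ is $y$-stable at $t_1$. Let $\varpi_*(W_1\cap W')$ be the saturation of $F$. If $P=F$, the values of $F$ at $0$ form a $y$-stable subspace of $S$, so they vanish. Then $F\subset\varpi_*(W_1(-0))$ and $s\tau\leq s(b-1)$. If $P=Q$, the map $\varpi_*W'\to Q$ extends to $\varpi_*W$, because $W=\sum_jy^jW'$. Then $\varpi_*(W/W_1)\subset Q$ and $s\tau\geq sb$. Both inequalities contradict Eq.(\ref{ab}), and the claim is proved.

The points of kind (b) form a fibre bundle over the set $\mathcal P^\circ$ of polynomials with distinct roots, with fibre $J\simeq E^m$. The map $J\to\cH_0^\circ$ is injective, since $L_i(-0)=L_i\cap W'$ can be recovered. The points of kind (a) give a section over $\mathcal P^\circ$, and its map to $\cH_0^\circ$ extends to $\mathcal P$. Take a loop in this section which exchanges two roots. It acts on $\pi_1(J)$ by exchanging two factors, but it is null-homotopic in $\cH_0^\circ$. So $\pi_1(J)\to\pi_1(\cH_0^\circ)$ is not injective, and (T) fails by Proposition \ref{prop:obs} (i).
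\end{proof}

We turn to affine data. Let $\mathsf Q$ be the root lattice of the star-shaped graph whose $i$-th leg has $\ell_i-1$ vertices. The graph is the extended Dynkin diagram of $D_4$, $E_6$, $E_7$ or $E_8$. Let $\bd$ be its minimal imaginary root, and let $\Delta\subset\overline{\mathsf Q}=\mathsf Q/\Zint\bd$ be the finite root system. For $\bb\in\mathsf Q$ denote the central coordinate by $b_{i0}$ and the coordinates on the $i$-th leg by $b_{ij}$, with $b_{i\ell_i}=0$. Set
\[
\chi(\bb)=\exp\Big(-2\pi\sqrt{-1}\sum_{i,j}\zeta_{ij}(b_{i,j-1}-b_{ij})\Big).
\]
This character determines $\cC$ up to addition. By Proposition \ref{prop:DS}, $\chi(\bd)=e^{2\pi\sqrt{-1}\tau}$ is a primitive $m$-th root of unity. So $\chi^m$ is a character of $\overline{\mathsf Q}$, and we set
\[
\Delta_\chi=\{\bb\in\Delta\mid\chi^m(\bb)=1\}.
\]
We recall the following facts on the multiplicative preprojective algebra attached to $\chi$.

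\begin{prop}$($\cite[\S\S1, 8]{CBS}, \cite{Yam}, \cite[\S5]{KS}$)$ \label{prop:quiver}\\
(i) $\overline M$ is the variety of semisimple modules of dimension vector $m\bd$, and $M$ is its simple locus. Characters conjugate under the Weyl group of $\mathsf Q$ give equivalent data.\\
(ii) The dimension vector of a simple module is a positive root in $\ker\chi$. Non-isomorphic simple modules of dimension vectors $\bb,\bb'$ have $\dim\mathrm{Ext}^1=-(\bb,\bb')$, and those with real dimension vector have no self-extensions. A positive real root in $\ker\chi$ which is not a sum of several positive roots in $\ker\chi$ is the dimension vector of a simple module.\\
(iii) $\overline M$ is normal. At $\bigoplus S_a^{n_a}$ it is formally isomorphic to the additive quiver variety, at the origin, for the $\mathrm{Ext}^1$-graph of the $S_a$ and the vector $(n_a)$.
\end{prop}

For an extended Dynkin graph and its minimal imaginary root, the variety in (iii) is the Kleinian singularity of the same type (\cite{Kro}).

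\begin{prop}\label{prop:affine}
Let $\cC$ be affine.\\
(i) If (T) holds, then $\Delta_\chi$ is of type $A_{\ell_1-1}+\dots+A_{\ell_k-1}$.\\
(ii) If $\Delta_\chi$ is of this type, then $\cC$ is equivalent to an elliptic datum.
\end{prop}
\begin{proof}
(i) Here $\dim M=2$, and $N=m\tau$ is prime to $m$. The stable bundles $W$ on $E$ of rank $m$ and degree $N+n$ form a curve $J$, which is isomorphic to $\mathrm{Pic}^{N+n}(E)$ by the determinant (\cite{Ati}). For $c\in\Cplx^*$, the saturated invariant subsheaves of $(\varpi_*W,c\,dx)$ come from subbundles of $W$. So this Higgs bundle is stable, and it is admissible by Proposition \ref{prop:sub}. The map $J\times\Cplx^*\to\cH_0^\circ$ is injective on each copy of $J$, and it is invariant under the deck group of $\varpi$. The quotient is a $J$-bundle over $\Cplx^*$ whose monodromy on $H_1(J,\Rat)$ has order $\ell$.

By (T), $\Gamma$ acts on $H_1(T,\Zint)\simeq\Zint^2$ through a cyclic group of rotations, of order $\ell'$ say. Proposition \ref{prop:obs} (ii) shows that $\ell$ divides $\ell'$. Let $(\ell'_i)$ be the tuple in Eq.(\ref{sign}) with $\ell'_1=\ell'$. Dividing first by the translations in $\Gamma$, we see that $T/\Gamma$ is the quotient of a two-dimensional torus by a rotation of order $\ell'$. It has one singular point of type $A_{\ell'_i-1}$ for each $i$.

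Now consider a point $\bigoplus S_a^{n_a}$ of $\overline M\setminus M$, and let $\bb_a$ be the dimension vector of $S_a$. Since $\chi(\bd)$ has order $m$, each $\bb_a$ is a real root. By Proposition \ref{prop:quiver} (ii) it determines $S_a$. So $\overline M\setminus M$ is finite. Both $\overline M$ and $T/\Gamma$ are normal affine surfaces containing $M$ with finite complement, and hence $\overline M\simeq T/\Gamma$.

The partial sum $\sum n_a\bb_a$ over a connected component of the $\mathrm{Ext}^1$-graph is isotropic and lies in $\ker\chi$. So it equals $m\bd$, and the graph is connected. As $(n_a)$ is a positive null vector of its Cartan matrix, the graph is extended Dynkin. The order of $\chi(\bd)$ shows again that $(n_a)$ is the minimal null vector. Thus the $\bb_a$ span in $\overline{\mathsf Q}$ a root lattice of the same type as the singular point.

If $\bb$ is the dimension vector of any other simple module, then $(\bb,\bb_a)\leq0$ and $\sum n_a(\bb,\bb_a)=0$. So $\bb$ is orthogonal to all the $\bb_a$. By connectedness, different singular points give orthogonal lattices. Hence $\overline{\mathsf Q}$ contains the lattice $\bigoplus A_{\ell'_i-1}$. Its rank is $4,6,7,8$ for $\ell'=2,3,4,6$, and the rank of $\overline{\mathsf Q}$ is the same function of $\ell$. Therefore $\ell'=\ell$ and this lattice has full rank. By orthogonality, every simple module with real dimension vector then occurs at one of these points.

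Each element of $\Delta_\chi$ lifts to a positive root in $\ker\chi$. By Proposition \ref{prop:quiver} (ii) and induction, this root is a sum of such dimension vectors and a multiple of $\bd$. So $\Delta_\chi$ is the root system of the lattice $\bigoplus A_{\ell_i-1}$.

(ii) Write $\chi^m=\exp(2\pi\sqrt{-1}(v,\cdot))$. Since $\Delta_\chi$ has full rank, $v$ is real and is a vertex of an alcove. After applying the Weyl group and a translation by $\overline{\mathsf Q}$, it is a vertex of the fundamental alcove. The diagram of $\Delta_\chi$ is then the extended diagram with the corresponding node removed. It has at least three components, so this node is the central one. Thus $\chi^m$ is unique up to the Weyl group.

By Proposition \ref{prop:DS} there is an elliptic datum with non-empty moduli space whose character $\chi'$ satisfies $\chi'(\bd)=\chi(\bd)$. It satisfies (T) by Proposition \ref{prop:HK} and Theorem \ref{thm:torus}, so (i) applies to it. We may therefore assume $\chi^m=(\chi')^m$. Then $\chi/\chi'$ is a character of $\overline{\mathsf Q}$ whose values are powers of $\chi(\bd)$. Hence
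\[
\chi(\bb)=\chi'(\bb+\psi(\bb)\bd)\quad\mbox{for some }\psi\in\mathrm{Hom}(\overline{\mathsf Q},\Zint).
\]
The map $\bb\mapsto\bb+\psi(\bb)\bd$ is a translation in the extended affine Weyl group. So it is the product of a diagram automorphism and an element of the Weyl group. A diagram automorphism permutes legs of equal length, and thus takes elliptic data to elliptic data. Proposition \ref{prop:quiver} (i) completes the proof.
\end{proof}

\section{Integral representation of solutions to Fuchsian system}\label{sec:main}

\begin{thm}\label{thm:main}
Let $D\subset\Proj^1$ be any finite set and $\cC$ any datum with $M(\cC)\neq\emptyset$. The following conditions are equivalent.\\
(i) Every $V\in M(\cC)$ is of Euler type, i.e., all solutions of all irreducible Fuchsian systems with local monodromy $\cC$ are Euler integrals.\\
(ii) The points of Euler type are not contained in a countable union of closed subvarieties of $M(\cC)$ of codimension at least two.\\
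(iii) $\cC$ is equivalent to a datum of rank one or to an elliptic datum.

These conditions imply $\dim M(\cC)\leq2$. A reduced datum satisfies them if and only if it is affine and $\Delta_\chi$ is of type $A_{\ell_1-1}+\dots+A_{\ell_k-1}$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:MC} the three conditions are invariant under equivalence, and they hold in rank one. So we may assume that $\cC$ is reduced. Proposition \ref{prop:HK} shows that (iii) implies (i), and Baire's theorem shows that (i) implies (ii). Assume (ii). Then (T) holds by Theorem \ref{thm:torus}, and $\cC$ is affine by Propositions \ref{prop:general} and \ref{prop:extended}. Proposition \ref{prop:affine} (i) gives the condition on $\Delta_\chi$, and this condition implies (iii) by Proposition \ref{prop:affine} (ii).
\end{proof}

The last assertion, together with Katz's algorithm for lowering the rank, is a finite test for the conditions. The codimension in (ii) cannot be increased. For example, take $n=2$, $k=6$ and eigenvalues $\pm1$ at each point. Then $\dim M=6$, and the local systems induced from the double covering of genus two form a family of dimension four.

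The following corollary gives the higher rank analogues of the case $O_2$, which corresponds to $\ell=2$.

\begin{cor}
Take $(\ell_i)$ from Eq.(\ref{sign}) and $n=\ell_1$. Let $C_i$ have a single eigenvalue $\xi_i$ and all Jordan blocks of size $\ell_i$, and assume that $\xi=\prod\xi_i$ satisfies $\xi^n=1$. If $\xi$ is a primitive $n$-th root of unity, then every point of the surface $M(\cC)$ is of Euler type. Otherwise at most countably many points are.
\end{cor}
\begin{proof}
The datum is affine with $m=1$, and $\Delta_\chi$ consists of the roots whose central coordinate is divisible by the order of $\xi$. If the order is $n$, these are the roots supported on the legs, modulo $\bd$. If the order is smaller there are further roots, since every integer occurs as a central coordinate of a real root.
\end{proof}

We return to Eq.(\ref{system}). An irreducible system with a scalar local monodromy is rigid, hence of Euler type. The remaining irreducible systems belong to a single datum $\cC_\theta$ with four non-scalar classes.

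\begin{cor}\label{cor:rank2}
Let $t\in\Cplx\setminus\{0,1\}$. If $(\theta_0,\theta_1,\theta_t,1-\theta_\infty)\in O_1\cup O_2$, then every point of $M(\cC_\theta)$ is of Euler type. For all other exponents, at most countably many points are of Euler type.
\end{cor}
\begin{proof}
The datum is affine of type $D_4$ with $m=1$. The values of $\log\chi/(2\pi\sqrt{-1})$ on the $24$ roots are, modulo $\Zint$,
\[
\pm\theta_0,\ \pm\theta_1,\ \pm\theta_t,\ \pm\theta_\infty,\qquad(\pm\theta_0\pm\theta_1\pm\theta_t\pm\theta_\infty)/2.
\]
There are three subsystems of type $4A_1$. One consists of the first eight roots, and the other two consist of the half-sums with an even or an odd number of minus signs. The first equals $\Delta_\chi$ exactly when the $\theta_i$ are integers with odd sum, which is the case $O_2$. If one of the others equals $\Delta_\chi$, then $\theta_i\pm\theta_j\in\Zint$ for $i\neq j$ and $\theta_i\notin\Zint$, which is the case $O_1$. Conversely, in the case $O_1$ the half-sums of exactly one parity are integers.
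\end{proof}

\section{Integral representation of solutions to Heun's equation}\label{sec:Heun}

Heun's equations with fixed exponents form only a curve in the surface $M(\cC_\theta)$. The codimension two in Theorem \ref{thm:main} is enough to treat them.

\begin{thm}\label{thm:Heun}
Fix $t\in\Cplx\setminus\{0,1\}$ and complex numbers $\alpha,\beta,\gamma,\delta,\epsilon$ with $\gamma+\delta+\epsilon=\alpha+\beta+1$. Consider the set of $q$ for which Eq.(\ref{Heun}) has a non-zero solution given by an Euler integral. This set is $\Cplx$ if Eq.(\ref{case1}) or Eq.(\ref{case2}) holds, and it is at most countable otherwise.
\end{thm}
\begin{proof}
The local monodromies have the same eigenvalues as those of Eq.(\ref{system}) with
\[
(\theta_0,\theta_1,\theta_t,\theta_\infty)=(1-\gamma,1-\delta,1-\epsilon,\alpha-\beta+2).
\]
The sum of these numbers is $4-2\beta$, so $O_1$ and $O_2$ correspond to Eq.(\ref{case1}) and Eq.(\ref{case2}). A reducible equation has a solution with rational logarithmic derivative, which is an Euler integral with $p=0$. The first assertion now follows from Proposition \ref{prop:equiv}, Corollary \ref{cor:rank2} and the remark preceding it.

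For the other exponents, Corollary \ref{cor:rank2} shows that the semisimplified monodromy of an equation with such a solution lies in a countable set. Indeed, reducible equations and those with a scalar local monodromy contribute only finitely many classes. It remains to find a loop along which the trace of the monodromy is a non-constant entire function of $q$.

Set $z=\varpi(x)$ for the double covering branched over $0,1,t,\infty$, and multiply $y$ by a suitable factor independent of $q$. Then Eq.(\ref{Heun}) takes its elliptic form $f''=(v(x)+B)f$, where $v$ is an elliptic function and $B$ is a non-constant affine function of $q$ (see \cite[\S7]{Tak}). Let $\omega$ be a non-zero period, and take a segment $[x_0,x_0+\omega]$ which avoids the ramification points. It projects to a loop in $U$. As $\omega\sqrt B\to+\infty$, the trace of the monodromy along the segment is $2\cosh(\omega\sqrt B)(1+o(1))$. So the trace is not constant, and it takes each value for at most countably many $q$.
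\end{proof}

\end{document}
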